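\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ma}{ma}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bE}{\mathbb E}
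\newcommand{\bV}{\mathbb V}
\newcommand{\bG}{\mathbf G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\bs}{\mathbin{\natural}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Algebraic actions of the mapping class group]{Algebraic actions of the mapping class group in dimension less than $6g-6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $g$ sufficiently large, no finite-index subgroup of the mapping class group of a closed surface of genus $g$ acts faithfully by automorphisms on a complex variety of dimension less than $6g-6$. The $\SL_2$ character variety attains this bound. This determines the invariant $\ma(g)$ of Cantat and Xie in large genus.
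\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge 3$, with mapping class group $\Mod(S)$. By a \emph{variety} we mean an irreducible complex quasi-projective variety. The group $\Mod(S)$ acts faithfully on the character variety
\[
\Hom(\pi_1S,\SL_2(\C))/\!/\SL_2(\C),
\]
which has dimension $6g-6$. Following Cantat and Xie \cite{CX}, let $\ma(g)$ be the least dimension of a variety on which some finite-index subgroup of $\Mod(S)$ acts faithfully by automorphisms. We prove that in large genus the character variety is optimal.

\begin{maintheorem}\label{thm:main}
There is $g_0$ such that $\ma(g)=6g-6$ for all $g\ge g_0$.
\end{maintheorem}

Cantat and Xie proved $2g-1\le\ma(g)\le 6g-6$. Much more is known about linear actions of the full group $\Mod(S)$. Franks--Handel \cite{FH} and Korkmaz \cite{Ko} showed that these are trivial below dimension $2g$, and Kim--Wan \cite{KW} give a superpolynomial lower bound for faithful ones. Those arguments use relations among Dehn twists, and the conjugacy of nonseparating twists, neither of which survives in a finite-index subgroup. In Theorem \ref{thm:main} the index is arbitrary.

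\para{Idea of proof}
The $p$-adic method of \cite{CX} attaches a vector field to each mapping class, and hence a space of vector fields $V_Y$ to each subsurface $Y$. As in \cite{FH,Ko}, the basic tool is that disjoint subsurfaces give commuting objects. To recover the symmetry lost in a finite-index subgroup, we place subsurfaces at random and let $g\to\infty$.

In the limit, the spaces $V_Y$ can be coordinatized in the manner of von Staudt, and this produces a local system of rank at most $3$ on average (Proposition \ref{prop:local}). Faithfulness rules out virtually solvable monodromy. An argument with heights shows that the vector fields must move the monodromy. As a result, a random subsurface of bounded genus carries a generic $\SL_2$-representation on which Dehn twists act by twist flows (Proposition \ref{prop:good}). Such subsurfaces account for all but $o(g)$ of the handles of $S$. Proposition \ref{prop:absorb} recovers six dimensions from each remaining handle, and this makes the count exact.

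There are actions of dimension $6g-7$ that closely resemble the character variety. An example is $\mathbb P H^1(S;\ad\rho)$, where $\rho:\pi_1S\to\SO_3$ has finite irreducible image. The height argument is needed to exclude faithful actions of this kind.

\para{Affine and projective spaces}
Finite-index subgroups of $\Mod(S)$ have trivial center, so Theorem \ref{thm:main} has the following consequence.

\begin{maincor}
For $g\ge g_0$, no finite-index subgroup of $\Mod(S)$ embeds in the group of polynomial automorphisms of $\C^{6g-7}$, or in $\GL_{6g-6}(\C)$.
\end{maincor}

\para{Beyond Theorem \ref{thm:main}}
The proof uses a limiting argument, and we obtain no value for $g_0$. It also starts from an invariant $p$-adic polydisk, which a group of birational transformations need not have.

\begin{question}
Is $\ma(g)=6g-6$ for every $g\ge3$? Does the same lower bound hold for birational actions?
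\end{question}

\section{Prior results}

A \emph{block} is a compact connected subsurface with one boundary component, and a \emph{handle} is a block of genus one. Curves are simple, closed and essential. Two curves \emph{cross} if their geometric intersection number is positive. We use the change-of-coordinates principle \cite{FM} freely.

\subsection{The work of Cantat and Xie}

\begin{theorem}[Cantat--Xie \cite{CX}; see also \cite{Ab}]\label{thm:CX}
Let a finitely generated group act faithfully by automorphisms on a variety of dimension $n$. Then for some prime $p\ge3$, a finite-index subgroup $\Gamma$ acts faithfully on the Tate algebra $\Q_p\langle x_1,\dots,x_n\rangle$, by algebra automorphisms satisfying $\|\gamma-1\|\le 1/p$.
\end{theorem}

When $\Gamma$ has finite index in $\Mod(S)$, we call this an \emph{analytic action of dimension $n$}. Let $K$ be the fraction field of the Tate algebra. A \emph{vector field} is a $K$-linear combination of the $\partial/\partial x_i$. It acts as a derivation on the algebraic closure $\overline K$, and we extend scalars to $\overline K$ when convenient.

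For $\gamma\in\Gamma$, the operator $X_\gamma=\log\gamma$ is a vector field. For general $\gamma\in\Mod(S)$, put $X_\gamma=X_{\gamma^m}/m$, where $\gamma^m\in\Gamma$. Write $X_c$ for the field of the Dehn twist about $c$. For a subsurface $Y$, let $\fl_Y$ be the Lie algebra over $\Q$ generated by the $X_\gamma$ with $\gamma$ supported in $Y$, and let $V_Y=K\fl_Y$.

If $Y$ and $Y'$ are disjoint then $[\fl_Y,\fl_{Y'}]=0$. An element $\gamma\in\Gamma$ carries $V_Y$ to $V_{\gamma Y}$, and it fixes every element of $K$ killed by $X_\gamma$.

The Baker--Campbell--Hausdorff series converges on the $X_\gamma$ with $\gamma\in\Gamma$. Hence the $\gamma\in\Gamma$ with $X_\gamma$ in a given closed Lie algebra form a subgroup. Moreover, the logarithms of its $j$th derived subgroup lie in the closure of the $j$th derived algebra. High powers of twists about crossing curves generate a nonabelian free group, so we obtain the following.

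\begin{lemma}\label{lem:free}
If $b$ and $c$ cross, the Lie algebra generated by $X_b$ and $X_c$ is not solvable.
\end{lemma}

\subsection{The work of Ivanov}

\begin{lemma}\label{lem:normal}
Let $Y$ be a block of genus at least $3$, and let $\Delta\le\Mod(Y)$ have finite index. A finite intersection of nonsolvable normal subgroups of $\Delta$ is nonsolvable.
\end{lemma}

\begin{proof}
By \cite{Iv}, each such subgroup contains independent pseudo-Anosov elements. Given two of the subgroups, choose one element from each so that the pair generates a nonabelian free group. The commutator subgroup of this free group lies in both.
\end{proof}

\subsection{The work of Goldman}\label{ss:goldman}

Let $C$ be a compact connected surface with boundary. Let $\rho:\pi_1C\to\SL_2(\overline K)$ be a representation, with adjoint local system $\fg$. A derivation $X$ of $\overline K$ gives the cocycle $\gamma\mapsto X(\rho(\gamma))\rho(\gamma)^{-1}$, whose class we denote by
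\[
z(X)\in H^1(C;\fg).
\]
We say that $X$ is \emph{trivial on} a subsurface if $z(X)$ restricts to zero there. For a curve $c$, let $\xi_c\in H_1(C;\fg)$ be the cycle $c$ with coefficient the traceless part of $\rho(c)$. Then
\[
\langle z(X),\xi_c\rangle=X(\tr\rho(c)).
\]
The Poincar\'e dual $\xi_c^\vee\in H^1(C;\fg)$ is the twist deformation along $c$ \cite{Go}.

Call $C$ \emph{ample} if its genus is at least $2$.

\begin{lemma}\label{lem:span}
Let $C$ be ample. For $\rho$ outside a proper closed subset of the character variety defined over $\Q$, we have $H^0(C;\fg)=H_0(C;\fg)=0$, and $H_1(C;\fg)$ is spanned by the $\xi_c$ for a fixed finite set of nonseparating curves $c\subset C$.
\end{lemma}

\begin{proof}
Choose a basis $x_1,\dots,x_r$ of $\pi_1C$ of disjoint nonseparating simple loops, with $x_1,x_2$ spanning a handle and the others in its complement. For suitable signs, the classes $x_i$, $x_1x_j^{\pm1}$ ($j>1$) and $x_2x_j^{\pm1}$ ($j>2$) are nonseparating curves. Their $3r-3$ traces are generically local coordinates on the character variety.
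\end{proof}

\subsection{The work of Zhang}

For $B\in\SL_2(\overline\Q)$, let $\hgt(B)$ be the logarithmic Weil height of an eigenvalue of $B$. Zhang's theorem states that an irreducible subvariety of $\mathbb G_m^r$ which is not a torsion coset has, for some $\delta>0$, no Zariski dense set of points with all coordinates of height less than $\delta$ (\cite{Zh}; \cite[Theorem 4.2.2]{BG}).

The identity $\tr A\tr B=\tr AB+\tr AB^{-1}$ places the eigenvalues of these four matrices on the irreducible hypersurface
\[
(x+x^{-1})(y+y^{-1})=u+u^{-1}+w+w^{-1}.
\]
This hypersurface is not a coset, and it is finite over the space of triples $(\tr A,\tr B,\tr AB)$. This gives the following.

\begin{corollary}\label{cor:zhang}
There are $\delta>0$ and a proper closed subset $\mathcal Z\subset\PGL_2^2$, defined over $\Q$, with the following property. If $(A,B)\in\SL_2(\overline\Q)^2$ maps outside $\mathcal Z$, then one of $A,B,AB,AB^{-1}$ has height at least $\delta$, and none of them has an eighth root of unity as an eigenvalue.
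\end{corollary}

\section{Commuting vector fields}

This section bounds the extent to which commuting Lie algebras can span the same directions. The main result is Proposition \ref{prop:sqrt}.

\begin{lemma}\label{lem:three}
Let $\fa,\fb_1,\fb_2$ be pairwise commuting Lie algebras of derivations of a field $F$. If $\fa\subset F\fb_1\cap F\fb_2$, then $\fa$ is abelian.
\end{lemma}

\begin{proof}
Write $X,X'\in\fa$ as $X=\sum f_iA_i$ and $X'=\sum h_jB_j$, with $A_i\in\fb_1$ and with the $B_j\in\fb_2$ linearly independent over $F$. From $[A_i,X']=0$ we get $A_ih_j=0$. Hence $Xh_j=0$, and $[X,X']=\sum(Xh_j)B_j=0$.
\end{proof}

\begin{corollary}\label{cor:half}
The span of $m$ pairwise commuting nonabelian Lie algebras of vector fields has dimension at least $m/2$.
\end{corollary}

\begin{proof}
Order the algebras. None lies both in the span of its predecessors and in the span of its successors. So in one of the two directions the span increases at least $m/2$ times.
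\end{proof}

\begin{proposition}\label{prop:sqrt}
Consider an analytic action of dimension $n$. Let $Y$ be a block of genus at least $3$, and let $\fb$ be generated by fields $X_\gamma$ with $\gamma$ supported off $Y$. Let $(b_j,d_j)$, $1\le j\le s$, be mutually disjoint pairs of crossing curves in $Y$. If $[X_{b_j},X_{d_j}]\in K\fb$ for all $j$, then $s^2\le n$.
\end{proposition}

\begin{proof}
Let $F\subset K$ be the field killed by $\fb$, and let $\fc$ be the centralizer of $\fb$ in $K\fb$. Then $\fc$ is a Lie algebra over $F$. Bracketing a shortest linear relation with $\fb$ shows that $F$-independent elements of $\fc$ are $K$-independent. Thus $\dim_F\fc\le n$.

For the same reason, every $F$-subalgebra $\fk\subset\fc$ equals $\fc\cap K\fk$. Its intersection with the derivations of the Tate algebra is therefore closed.

Let $\fa_j\subset\fc$ be the derived algebra of the algebra generated by $X_{b_j},X_{d_j}$. It is nonsolvable by Lemma \ref{lem:free}. Let $\fk_1,\dots,\fk_e$ be the kernels of the projections of $\fc$ to its simple quotients; their intersection is the radical. The group $\Gamma\cap\Mod(Y)$ acts semilinearly on $\fc$, and a finite-index subgroup $\Delta$ preserves each $\fk_i$. So
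\[
\Delta_i=\{\gamma\in\Delta: X_\gamma\in\fk_i\}
\]
is normal in $\Delta$, and $\bigcap\Delta_i$ is solvable. By Lemma \ref{lem:normal}, some $\Delta_i$ is solvable.

Every $\fa_j$ has nonsolvable image in $\fc/\fk_i$. Otherwise $\Delta_i$ would contain a term of the derived series of the free group generated by powers of the two twists. The simple factors of $(\fc/\fk_i)\otimes\overline F$ are Galois conjugate, so each contains $s$ commuting copies of $\mathfrak{sl}_2$. Such a factor has rank at least $s$, and hence dimension at least $s^2$.
\end{proof}

\section{A local system on a random subsurface}\label{sec:random}

Throughout Sections \ref{sec:random}--\ref{sec:good} we fix a sequence of analytic actions with $g\to\infty$ and $n\le6g$. Limits are taken along a nonprincipal ultrafilter. The goal of this section is Proposition \ref{prop:local}, which extracts a local system from the spaces $V_Y$.

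\subsection{Random configurations}

We put a finite family of subsurfaces in \emph{random position} by applying $\omega\in\Mod(S)$, with the coset $\Gamma\omega$ uniformly distributed. Every event we consider is unchanged by the action of $\Gamma$. Its probability therefore depends only on the $\Mod(S)$-orbit of the family. We refer to this as \emph{invariance}. \emph{With high probability} means with probability tending to $1$.

Let $L=\lfloor g^{1/3}\rfloor$, and let $t$ be any sequence of integers with
\begin{equation}\label{eq:t}
tL=g-g^{2/3}+O(L).
\end{equation}
Take disjoint blocks $B_1,\dots,B_t$ of genus $L$, and put
\[
T=V_{B_1}+\dots+V_{B_t},\qquad \overline V_Y=V_Y+T.
\]

\begin{lemma}\label{lem:tail}
Let $Z,Z'$ be blocks of fixed genus, disjoint from each other and from the $B_i$. Put the whole family in random position.
\begin{enumerate}
\item If $Z$ has genus $h$, then $\bE\dim\overline V_Z/T\le 6h+o(1)$.
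\item If $b,d$ are fixed crossing curves in $Z$, then $[X_b,X_d]\notin\overline V_{Z'}$ with high probability.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $B_i$ contain $M=(1-o(1))g/h$ disjoint blocks $Z_1,\dots,Z_M$ of genus $h$. Put $Z_0=Z$. The dimensions of $V_{Z_i}$ modulo $\sum_{j\ne i}V_{Z_j}$ have the same expectation, and their sum is at most $n$.

(2) Some block disjoint from $Z'$ and the $B_i$ contains on the order of $g^{2/3}$ disjoint copies of $Z$. By Proposition \ref{prop:sqrt}, the assertion fails for at most $\sqrt{6g}$ of them. Now use invariance.
\end{proof}

We pass to the ultraproduct of the finite probability spaces, with its Loeb measure \cite{Lo}. We also pass to the ultraproduct of the fields, still denoted by $K$. Countably many statements that hold with high probability now hold simultaneously almost surely. Conversely, a first-order statement that holds almost surely holds with high probability. Until the end of Section \ref{sec:monodromy}, all assertions are meant almost surely.

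\subsection{Bands}

A \emph{pole} along an arc $J$ is an increasing union of blocks of unbounded genus, each having $J$ in its boundary. Glue two poles $A$ and $\Sigma^+$ along their common arc $I$. Every compact part of $A\cup\Sigma^+$ embeds in $S$, away from the $B_i$, once $g$ is large. Thus $\overline V_Y$ is defined in the limit for compact $Y\subset A\cup\Sigma^+$. For noncompact $Y$ we take the union over its compact subsurfaces.

A \emph{band} is a thickened nonseparating arc in $\Sigma^+$ with both feet on $I$. We orient it from left to right and regard it as an element of $\pi_1(\Sigma^+,I)$. A \emph{system} is a finite set of disjoint bands with linearly independent homology classes. Its \emph{diagram} records the order of the feet; for instance, $abab$ is the diagram of a handle.

A \emph{slide} moves a foot lying immediately to the left of one foot of another band to the position immediately to the right of that band's other foot, or conversely. It does not change the subsurface that the system spans together with $A$. The two old bands and the new band form a \emph{triangle} $\{\gamma,\delta,\gamma\delta\}$. Any two systems spanning the same block are related by slides \cite[Theorem 5.3]{Be}.

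If a system $Y$ is attached to a pole $P$ along $J$, put
\[
E_P(Y)=\overline V_{P\cup Y}/\overline V_P.
\]
Write $E(Y)=E_A(Y)$, and write $U(\gamma)=E(\gamma)$ for a single band.

\begin{lemma}\label{lem:pole}
The space $E_P(Y)$ is finite-dimensional. If $Y$ spans a block of genus $h$, then $\bE\dim E_P(Y)\le6h$. If $P'\subset P$ is another pole along $J$, then $E_{P'}(Y)\to E_P(Y)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $Q\subset P$ be a block with $J\subset\partial Q$. By invariance, the law of the rank of
\begin{equation}\label{eq:rank}
V_{Q\cup Y}\longrightarrow E_P(Y)
\end{equation}
depends only on the diagram of $Y$ and the genus $m$ of $Q$.

Suppose that $Y$ spans a block of genus $h$, and let $d$ be the expected rank. Attach copies $Y_1,\dots,Y_s$ side by side to $A$, and take $Q\subset A$. The spaces $V_{Q\cup Y_i}$ have expected dimension $d$ modulo $\overline V_{P_i}$, where $P_i$ is the pole $A\cup\bigcup_{j\ne i}Y_j$. Lemma \ref{lem:tail}(1) gives $sd\le6(m+sh)$. Letting $s$ and then $m$ tend to infinity proves the bound. Every diagram is contained in the diagram of a block, so $E_P(Y)$ is always finite-dimensional.

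It follows that \eqref{eq:rank} is surjective with probability tending to $1$ as $m\to\infty$. Taking $Q\subset P'$ shows that $E_{P'}(Y)\to E_P(Y)$ is surjective. The two dimensions have the same law, so they are equal.
\end{proof}

Taking $P=A\cup Y'$ and $P'=A$ gives the following.

\begin{corollary}\label{cor:sum}
Let $Y'\cup Y$ be a system. Suppose that $Y'$ spans a block, and that no foot of $Y'$ lies between two feet of $Y$. Then $E(Y'\cup Y)=E(Y')\oplus E(Y)$.
\end{corollary}

\begin{proposition}\label{prop:bands}
There is a random integer $k$, with $\bE k\le3$, such that $\dim U(\gamma)=k$ for every band $\gamma$, and $E(Y)=\bigoplus_{\gamma\in Y}U(\gamma)$ for every system $Y$.
\end{proposition}

\begin{proof}
By invariance, a statement proved for one system holds for every system with the same diagram.

\emph{Unlinked bands.} Suppose that the diagram of $Y$ is a concatenation of words $aa$ and $abab$. Complete each word $aa$ to a handle. Applying Corollary \ref{cor:sum} with all but one of the words completed shows that $E(Y)$ is the direct sum of the spaces of its words.

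The diagram $abba$ is contained in $acbbac$. So nested bands also have $U(a)\cap U(b)=0$.

Now let $\gamma,\delta$ be side by side. Then $U(\gamma\delta)\subset U(\gamma)\oplus U(\delta)$ meets both summands trivially. The three dimensions have the same law, so they are equal. Any two bands are side by side with a common third band. Hence all the spaces $U(\gamma)$ have one dimension $k$.

\emph{Linked bands are independent.} Let $(a,b)$ be a handle, and let $\gamma_1,\dots,\gamma_s$ be side by side on its right. The space $U(b\gamma_i)\subset U(b)\oplus U(\gamma_i)$ projects isomorphically to $U(\gamma_i)$. These $s$ spaces are therefore independent, and
\[
\sum_i\dim\bigl(U(a)\cap U(b\gamma_i)\bigr)\le k.
\]
Each $(a,b\gamma_i)$ is a handle. Taking expectations and letting $s\to\infty$ gives $U(a)\cap U(b)=0$.

\emph{Linked bands span.} Perform the two slides
\[
c\,d\,a\,b\,a\,b\,c\,d\ \longrightarrow\ c'\,d\,a\,c'\,b\,a\,b\,d\ \longrightarrow\ c'\,d\,c'\,b\,a'\,b\,a'\,d,
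\]
where $c'=cb^{-1}$ and $a'=a^{-1}d$. Corollary \ref{cor:sum} gives $E(a,b,c,d)=E(c',d)+E(b,a')$. The system $(c',d,a)$ slides to one with diagram $c'\,a\,c'\,a\,a'\,a'$, so $E(c',d)\subset E(c',a)+U(a')$. Therefore
\[
E(a,b,c,d)=E(c',a)+E(b,a')\subset E(a,b,c)+E(a,b,d).
\]
Both systems on the right slide to the diagram $ababcc$, and both contain $(a,b)$. Write $e=\bE\dim E(a,b)$. Taking expectations gives $2e\le2(e+\bE k)-e$, that is, $e\le 2\bE k$. Hence $E(a,b)=U(a)\oplus U(b)$, and $\bE k\le 3$ by Lemma \ref{lem:pole}.

The sum $\sum_{\gamma\in Y}U(\gamma)$ is now unchanged by slides. Every system slides to a concatenation of words $aa$ and $abab$, which finishes the proof.
\end{proof}

\subsection{Coordinates}

Remove one handle from each end of $\Sigma^+$, and call the remainder $\Sigma$. Let $x$ be a band in the left handle and $y$ a band in the right handle. Put $\pi=\pi_1(\Sigma)$ and $\bV=U(x)$, and let $E$ be the sum of the $U(\gamma)$ over all bands of $\Sigma$. Linear maps of $\bV$ act on the right.

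\begin{proposition}\label{prop:local}
There are a homomorphism $\varrho:\pi\to\GL(\bV)$ and linear maps $v\mapsto v\otimes\gamma$ from $\bV$ to $E$, for $\gamma\in\pi$, such that
\begin{equation}\label{eq:cocycle}
v\otimes\gamma\delta=v\otimes\gamma+v\varrho(\gamma)\otimes\delta,
\end{equation}
and $U(\gamma)=\bV\otimes\gamma$ for every band $\gamma$ of $\Sigma$. If $c$ is the curve freely homotopic to a band $\gamma$, then the image of $X_c$ in $E$ is $w\otimes\gamma$ for some $w\ne0$ fixed by $\varrho(\gamma)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:bands}, the space of each side of a triangle is the graph of an isomorphism between the spaces of the other two sides. So we may define isomorphisms $\tau:\bV\to U(y)$, $\varrho(\gamma)$ and $v\mapsto v\otimes\gamma\in U(\gamma)$ by
\begin{gather*}
U(xy)=\{v+v\tau\},\qquad U(x\gamma)=\{v+v\otimes\gamma\},\\
U(x\gamma y)=\{v+v\otimes\gamma+v\varrho(\gamma)\tau\}.
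\end{gather*}
Moving the leftmost corner of a triangle across $x$, or its rightmost one or two corners across $y$, gives another triangle. The triangles $x\cdot\gamma y=x\gamma y$ and $xy\cdot y^{-1}\gamma y=x\gamma y$ give
\begin{gather}
U(\gamma y)=\{w\otimes\gamma+w\varrho(\gamma)\tau\},\notag\\
U(y^{-1}\gamma y)=\{w\otimes\gamma+(w\varrho(\gamma)-w)\tau\}.\label{eq:conj}
\end{gather}
Let $\{\gamma,\delta,\gamma\delta\}$ be a triangle in $\Sigma$. Use the two triangles
\[
x\gamma\delta y=x\gamma\cdot\delta y=x\gamma y\cdot y^{-1}\delta y
\]
to write the element of $U(x\gamma\delta y)$ lying over $v$ in two ways:
\[
v+v\otimes\gamma+w\otimes\delta+w\varrho(\delta)\tau
=v+v\otimes\gamma+v\varrho(\gamma)\tau+w'\otimes\delta+(w'\varrho(\delta)-w')\tau.
\]
The bands $x,\gamma,\delta,y$ form a system, so $w=w'=v\varrho(\gamma)$. Thus \eqref{eq:cocycle} and the identity $\varrho(\gamma\delta)=\varrho(\gamma)\varrho(\delta)$ hold for triangles.

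Extend $\varrho$ and $\otimes$ from a standard free basis of $\pi$ by these two rules. Every band is reached from that basis by slides, so the extension agrees with the definition on all bands.

Finally, $X_c$ lies in both $U(\gamma)$ and $U(y^{-1}\gamma y)$. By \eqref{eq:conj} it equals $w\otimes\gamma$ with $w\varrho(\gamma)=w$. If $X_c$ were in $\overline V_A$, so would be its bracket with the field of a curve crossing $c$. This contradicts Lemma \ref{lem:tail}(2), so $w\neq0$.
\end{proof}

\section{The monodromy}\label{sec:monodromy}

Here we identify $\varrho$ as the adjoint of a generic $\SL_2$-representation (Proposition \ref{prop:adjoint}). Let $\bG$ be the Zariski closure of $\varrho(\pi)$. Number the handles of $\Sigma$ from left to right, and let $\Sigma_m$ be spanned by the handles numbered $m$ and higher.

\subsection{The Zariski closure}

\begin{lemma}\label{lem:dense}
For every $m$, the values of $\varrho$ on the bands of $\Sigma_m$ are Zariski dense in $\bG$. Its values on the handles $(a,b)$ of $\Sigma_m$ are Zariski dense in $\bG^2$.
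\end{lemma}

\begin{proof}
The closures of the groups $\varrho(\pi_1\Sigma_m)$ decrease with $m$. By invariance, the law of their dimension and number of components does not depend on $m$. So they all equal $\bG$.

The closures of the sets of values on bands also decrease, and so they stabilize to a closed set $D$. The product of two side-by-side bands is a band, so $DD\subset D$. A nonempty closed subsemigroup of an algebraic group is a subgroup. Hence $D=\bG$.

Let $(a,b)$ be a handle, and let $w,w'$ be side-by-side bands on its right. Then $(bw,a^{-1}bww')$ is a handle. This gives the second assertion.
\end{proof}

The next lemma rests on the phenomenon that makes the Magnus representation unfaithful; compare \cite{Su}.

\begin{lemma}\label{lem:solvable}
The identity component $\bG^0$ is not solvable.
\end{lemma}

\begin{proof}
Suppose that it is. Let $\Phi$ be the action of $\pi$ on $\bV\oplus E$ given by
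\[
(v,e)\Phi(\gamma)=(v\varrho(\gamma),\,e+v\otimes\gamma).
\]
By Lemma \ref{lem:dense}, there are three side-by-side handles that $\varrho$ maps into $\bG^0$. Their boundary loops map into the unipotent group $[\bG^0,\bG^0]$. So the images of these loops under $\Phi$ generate a nilpotent group.

Let $Q$ be the four-holed sphere between the three handles and the boundary of the block that they span. An element of $\Mod(Q)$ conjugates the group of each handle by a word in the three boundary loops. The group $\Mod(Q)$ acts on each nilpotent quotient of the fundamental groupoid of $Q$ through a nilpotent group, and it contains a nonabelian free group. Hence for some $\psi\ne1$ in $\Mod(Q)$, all three words lie in $\ker\Phi$. Then $\Phi\circ\psi=\Phi$, and so $U(\psi\gamma)=U(\gamma)$ for every band $\gamma$.

Choose a nonseparating curve $d$ with $\psi d\ne d$. Choose a curve $b$ that is nonseparating in $\Sigma\setminus d$ and crosses $\psi d$. Represent $b$ and $d$ by side-by-side bands.

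The field $X_b$ normalizes $\overline V_{A\cup d}=\overline V_{A\cup\psi d}$, which contains $X_{\psi d}$. Likewise $X_{\psi d}$ normalizes $\overline V_{A\cup\psi b}=\overline V_{A\cup b}$, which contains $X_b$. Therefore
\[
[X_b,X_{\psi d}]\in\overline V_{A\cup d}\cap\overline V_{A\cup b}=\overline V_A.
\]
This contradicts Lemma \ref{lem:tail}(2).
\end{proof}

\begin{corollary}\label{cor:pgl}
We have $k=3$, and there is a surjection $\bG\to\PGL_2$. There is $e\in\{2,4\}$ with the following property. If the image of an element of $\bG$ lifts to $\SL_2$ with eigenvalues $\lambda^{\pm1}$, then that element has eigenvalues $1,\mu,\mu\lambda^e$ for some $\mu$.
\end{corollary}

\begin{proof}
Suppose that $k\le3$. By Proposition \ref{prop:local} and Lemma \ref{lem:dense}, every element of $\bG$ has eigenvalue $1$. So $\bG$ does not contain $\SL_k$ when $k\ge2$. Lemma \ref{lem:solvable} then forces $k=3$, and leaves two cases.

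In the first case $\bG$ lies between $\SO_3$ and its product with the scalars. The eigenvalue condition gives $\bG=\SO_3$, and $e=4$. In the second case the composition factors have dimensions $2$ and $1$, and the image of $\bG$ on the first contains $\SL_2$. The eigenvalue condition makes the second factor trivial, and $e=2$.

In particular $k\ge3$ almost surely. Since $\bE k\le3$, we have $k=3$.
\end{proof}

Lift the resulting homomorphism of the free group $\pi$ to $\rho:\pi\to\SL_2(\overline K)$. Define $\fg$ and $z(X)\in H^1(\Sigma;\fg)$ as in Section \ref{ss:goldman}.

\begin{lemma}\label{lem:locality}
If $\gamma$ is a band of $\Sigma$, then every $X\in\overline V_{A\cup\gamma}$ is trivial on $\Sigma\setminus\gamma$. In particular, $z$ induces a linear map $E\to H^1(\Sigma;\fg)$.
\end{lemma}

\begin{proof}
We may assume that $X$ lies in some $\fl_{B_i}$, or in $\fl_{Q\cup\gamma}$ for a block $Q\subset A$.

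Every compact part of $\Sigma\setminus\gamma$ lies in the span of a system $Y$ attached along an arc $J$ to the left of $\gamma$. Add bands $x',y'\subset\Sigma\setminus\gamma$ along $J$, one on each side of $Y$. By \eqref{eq:cocycle}, the construction of Proposition \ref{prop:local} with $x',y'$ in place of $x,y$ gives a conjugate of $\varrho|_Y$.

Join the handles of $A$ outside $Q$ to $J$ along the boundary. This gives a pole $A'\subset A$ such that $A'\cup x'\cup Y\cup y'$ is disjoint from an isotopic copy of $Q\cup\gamma$. By Lemma \ref{lem:pole}, the construction may be carried out in $E_{A'}(x'\cup Y\cup y')$. Bracketing with $X$ is a connection on this space, and it preserves every subspace used in the construction. So $X$ kills the traces of $\varrho|_Y$, and hence those of $\rho|_Y$.

Thus $X$ kills all traces on $\Sigma\setminus\gamma$. Since $\rho$ has Zariski dense image there, $X$ is trivial on $\Sigma\setminus\gamma$. Letting $\gamma$ vary shows that $\overline V_A$ kills all traces on $\Sigma$.
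\end{proof}

\subsection{Heights}

We show next that $z\ne0$. For a representation with an actual finite mapping class group orbit, one could appeal to \cite{BGMW} or \cite{LL}. At a finite stage of our sequence, however, only boundedly many trace relations are known to hold, while the index of $\Gamma$ is unbounded. We use heights instead.

\begin{lemma}\label{lem:height}
For $\delta>0$ there is $C(\delta)$ with the following property. Let $A,B\in\SL_2(\overline\Q)$, with $\hgt(B)\ge\delta$. Then at most $C(\delta)$ integers $j$ satisfy both $\tr AB^j\ne0$ and $\hgt(AB^j)\le\hgt(B)$.
\end{lemma}

\begin{proof}
Write $t_j=\tr AB^j=u\lambda^j+w\lambda^{-j}$. Work in a number field, with the usual normalized weights $n_v$ on its places. Put $r_v=|\log|\lambda|_v|$, so that $\sum n_vr_v=2\hgt(B)$. For each $j$ to be counted, $t_j$ has height at most $2\hgt(B)+\log2$. Hence
\begin{equation}\label{eq:height}
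\sum_v n_v\bigl|\log|t_j|_v\bigr|\le M\hgt(B),\qquad M=4+2/\delta.
\end{equation}

Call $v$ \emph{large} if it is finite with $r_v>0$, or infinite with $r_v\ge\delta$. The large places have total mass $\sum n_vr_v\ge\hgt(B)$. By \eqref{eq:height}, each counted $j$ satisfies
\begin{equation}\label{eq:small}
\bigl|\log|t_j|_v\bigr|\le2Mr_v
\end{equation}
on a set of large places carrying at least half of this mass.

Fix a large place $v$. For all but $1+1/\delta$ values of $j$, the number $\log|t_j|_v$ is within $r_v/\delta$ of $\log|u\lambda^j|_v$ or of $\log|w\lambda^{-j}|_v$. These are affine in $j$, with slopes $\pm r_v$. So the number of $j$ satisfying \eqref{eq:small} at $v$ is bounded in terms of $\delta$. Averaging over the large places proves the lemma.
\end{proof}

\begin{lemma}\label{lem:moves}
The map $z:E\to H^1(\Sigma;\fg)$ is nonzero.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that $z=0$ and that $e$ takes a given value, and suppose that it has positive probability. It is invariant under mapping classes of $\Sigma$. Take $\delta$ and $\mathcal Z$ from Corollary \ref{cor:zhang}. By Lemma \ref{lem:dense} and countability, there is a fixed handle $H=(a,b)$ such that, with probability $\theta>0$, the event $\mathcal E$ holds and $(\rho(a),\rho(b))$ maps outside $\mathcal Z$.

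For a curve $c$, put $\sigma(c)=\lambda^e+\lambda^{-e}$, where $\lambda$ is an eigenvalue of $\rho(c)$. This is a rational function of the coefficients of the characteristic polynomial of $\varrho(c)$. On $\mathcal E$ it is killed by $V_H$.

Fix an integer $m$ and $\varepsilon>0$. In the definition of $\varrho$, replace $U(\gamma)$ by the image of $V_{Q\cup\gamma}$ modulo $\overline V_{Q'}$, for large blocks $Q\subset Q'\subset A$. This gives a formula for $\sigma(b)$ that makes sense at each finite stage, as a partially defined function $\sigma(\omega)$. For $\psi\in\Mod(H)$, the value $\sigma(\omega\psi)$ is the corresponding formula for $\sigma(\psi b)$. Only finitely many $\psi$ are used below. We choose $Q,Q'$ so that all of these formulas are correct outside a set of probability $\varepsilon$.

Declare $\sigma(\omega)$ undefined unless it is fixed by $\Gamma\cap\Mod(\omega H)$. This discards no correct value on $\mathcal E$. On each orbit of $\Mod(H)$ in $\Gamma\backslash\Mod(S)$, use representatives of the form $\omega_0\psi$. Then $\sigma$ is a well-defined partial function on this finite orbit.

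At each point of the orbit choose, if possible, $A,B\in\SL_2(\overline K)$ that reproduce the values of $\sigma$ on $b$ and on $ab^j$ for $|j|\le m$. Choose them outside $\mathcal Z$ if possible. By the Nullstellensatz, we can specialize these finitely many values and matrix entries to $\overline\Q$, simultaneously over the whole orbit. We do so preserving the conditions $\sigma\ne\pm2$ and $(A,B)\notin\mathcal Z$. The specialized values of $\sigma$ define heights $\hgt(c)$, equivariantly for $\Mod(H)$.

Let $\mathcal F_j$ be the event that $\mathcal E$ holds and
\[
\hgt(b)\ge\delta,\qquad\hgt(ab^j)\le\hgt(b),\qquad\sigma(ab^j)\ne\pm2.
\]
By invariance, all the $\mathcal F_j$ have the same probability.

With probability at least $\theta-\varepsilon$, the event $\mathcal E$ holds and Corollary \ref{cor:zhang} applies to $a,b,ab,ab^{-1}$. Take the curve of largest height among these four, together with another of them that meets it once. The group $\Mod(H)$ is transitive on such pairs of curves. So $\mathcal F_0$ has probability at least $(\theta-\varepsilon)/4$.

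By Lemma \ref{lem:height}, outside a set of probability $\varepsilon$ at most $C(\delta)$ of the events $\mathcal F_1,\dots,\mathcal F_m$ hold. Thus
\[
m(\theta-\varepsilon)/4\le C(\delta)+m\varepsilon.
\]
This is false for $\varepsilon$ small and $m$ large.
\end{proof}

\begin{proposition}\label{prop:adjoint}
The map $z$ is injective on $E$. For each nonseparating curve $c\subset\Sigma$, the class $z(X_c)$ is a nonzero multiple of $\xi_c^\vee$. For each block $Z\subset\Sigma$, the character of $\rho|_Z$ is a generic point of the character variety over $\Q$. If $Z$ has genus $h\ge2$, then $\dim\overline V_Z/T\ge6h-3$.
\end{proposition}

\begin{proof}
The classes in $H^1(\Sigma;\fg)$ that vanish on $\Sigma\setminus\gamma$ are the duals of the relative cycles $u\otimes\gamma$, with $u$ in the fiber of $\fg$ at $I$. For the bands of a system these spaces are independent, because $H^0$ vanishes on the complement. By Lemma \ref{lem:locality}, $z(v\otimes\gamma)$ is dual to $vm_\gamma\otimes\gamma$ for some linear map $m_\gamma:\bV\to\fg$.

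Let $\gamma,\delta$ be side by side, with $\gamma$ on the left. Then \eqref{eq:cocycle} gives
\[
m_{\gamma\delta}=m_\gamma,\qquad\varrho(\gamma)m_\delta=m_\gamma\operatorname{Ad}\rho(\gamma).
\]
Any two bands have a common band on their left. So $m_\delta$ is independent of $\delta$, and it is a map of $\pi$-modules. It is nonzero by Lemma \ref{lem:moves}. Since $\fg$ is irreducible and $k=3$, it is an isomorphism. Hence $z$ is injective.

The duals of the cycles $u\otimes\gamma$ span $H^1(Z;\fg)$. So derivations move the character of $\rho|_Z$ in every direction, and this character is generic. The assertion about $X_c$ now follows from Proposition \ref{prop:local}. The last assertion follows from Lemma \ref{lem:span}, since $H_1(Z;\fg)$ has dimension $6h-3$ and injects into $H^1(\Sigma;\fg)$.
\end{proof}

\section{Good blocks}\label{sec:good}

We return to finite genus. The representation $\rho$ was constructed using $T$ and $A$, which occupy most of the surface. In this section we show that its traces can be read from five twists in a single handle, modulo any large family of blocks. They are then killed by most vector fields supported away from that handle.

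\begin{proposition}\label{prop:good}
Fix a block $G$, a finite set $\mathcal C$ of pairs $(a,b)$ of curves in $G$ meeting once, a proper closed subset of the character variety of $G$ defined over $\Q$, and an integer $h\ge1$. Let $\mathcal A_1,\mathcal A_2,\mathcal A_3$ be families of $\lfloor g/4h\rfloor$ blocks of genus $h$, all disjoint from each other and from $G$. Put everything in random position. With high probability there is $\rho:\pi_1G\to\SL_2(\overline K)$, outside the given closed subset, such that for all $(a,b)\in\mathcal C$:
\begin{enumerate}
\item $z(X_b)$ is a nonzero multiple of $\xi_b^\vee$;
\item $V_Y$ kills $\tr\rho(b)$ whenever $Y$ is disjoint from $a\cup b$ and from every block of some $\mathcal A_i$.
\end{enumerate}
\end{proposition}

For a handle $H=(a,b)$, write $X_j=X_{ab^j}$. Let $W_H$ be the span of $X_b,X_{-1},X_0,X_1,X_2$. Differentiating the trace identity gives
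\begin{equation}\label{eq:trace}
\xi_{ab^{j+1}}+\xi_{ab^{j-1}}=\tr\rho(b)\,\xi_{ab^j}+\tr\rho(ab^j)\,\xi_b.
\end{equation}
By Proposition \ref{prop:adjoint}, $W_H$ therefore has dimension $3$ modulo $\overline V_A$. Both $(X_b,X_{-1},X_1)$ and $(X_b,X_0,X_2)$ are bases. Let $\beta$ be the coefficient of $X_1$ when $X_0$ is written in the first basis. Let $\beta'$ be the coefficient of $X_0$ when $X_1$ is written in the second. The unknown scalar multiples cancel in the product, and \eqref{eq:trace} gives
\begin{equation}\label{eq:beta}
\beta\beta'=(\tr\rho(b))^{-2}.
\end{equation}

\begin{lemma}\label{lem:relations}
Fix $0<\eta<1$. Let $H,H_1,\dots,H_M$ be disjoint handles in random position, with $M=\lfloor\eta g\rfloor$. With high probability, $W_H$ has dimension at most $3$ modulo $\sum V_{H_j}$.
\end{lemma}

\begin{proof}
The preceding sections apply with $t-1$, $t$ or $t+1$ blocks $B_i$, since all three choices satisfy \eqref{eq:t}. Take disjoint blocks $B_0,\dots,B_t$ of genus $L$, and put
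\[
T_i=\sum_{j\ne i}V_{B_j},\qquad\Omega=\bigcap_iT_i.
\]
The codimension of $\Omega$ in $\sum V_{B_i}$ is $\sum_i\dim(V_{B_i}+T_i)/T_i$.

Fix $h\geq 2$, and choose $\lfloor L/h\rfloor$ disjoint blocks of genus $h$ in $B_0$. Single out one of them. By invariance, the others may be placed inside one further block of genus $L$. Proposition \ref{prop:adjoint}, applied with $t+1$ blocks, shows that the chosen block contributes at least $6h-3$ dimensions modulo $T_0$ and the others, with high probability. As $h$ is arbitrary,
\[
\bE\dim(V_{B_0}+T_0)/T_0\ge(6-o(1))L.
\]
Since $n\le6g$, it follows that $\bE\dim\Omega=o(g)$.

Now let $H\subset B_i$ be a handle. Apply the preceding sections with $t-1$ blocks, placing a large compact part of $A$ inside a further one. This shows that, with high probability, $W_H$ has dimension at most $3$ modulo $T_i$. Note that $W_H\cap T_i=W_H\cap\Omega$.

Finally, choose $M+1$ handles at random from decompositions of the $B_i$ into handles. At most $\dim\Omega$ of the spaces $W_H\cap\Omega$ are not contained in the sum of the others. So a given one is contained in the sum of the others with high probability. The lemma follows by invariance.
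\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
By invariance we may place $G$ in $\Sigma$, and the three families inside the blocks $B_i$. Put $J_i=\sum_{Z\in\mathcal A_i}V_Z\subset T$. By Lemma \ref{lem:relations}, the five fields of each handle in $\mathcal C$ satisfy the same linear relations modulo $J_i$ as they do modulo $\overline V_A$.

So almost surely there is $\rho$, outside the given subset, which satisfies (1) and satisfies \eqref{eq:beta} with $\beta,\beta'$ computed modulo each $J_i$. This is a first-order statement, so it holds with high probability.

Let $Y$ be as in (2). An element of $\fl_Y$ normalizes $J_i$ and commutes with the five fields. Bracketing it with the two relations shows that it kills $\beta$ and $\beta'$. By \eqref{eq:beta}, it kills $\tr\rho(b)$.
\end{proof}

\section{Absorbing a handle}\label{sec:absorb}

This section concerns a single analytic action. We show that a good block, together with an arbitrary handle attached to it, accounts for six dimensions per unit of genus. The precise statement is Proposition \ref{prop:absorb}.

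\subsection{The statement}

Let $G=R\bs Z\bs N$ consist of blocks of genus $2,h,2$, joined in this order by two strips. Let $\sfp,\sfq$ be linked bands outside $G$, attached along an arc of $\partial Z$ that runs from one strip to the other. Put $Y=Z\cup\sfp\cup\sfq$.

In Section \ref{ss:lanes} we fix $h$. The argument then refers to a fixed finite collection of ample subsurfaces $C\subset G$, among which we include $R$, $N$, $Z\bs N$ and $G$. Assume that $\rho:\pi_1G\to\SL_2(\overline K)$ satisfies the following for each of them.
\begin{itemize}
\item[(G1)] $\rho|_C$ is irreducible and $H^0(C;\fg)=0$. The space $H_1(C;\fg)$ is spanned by the $\xi_d$ for a fixed finite set of nonseparating curves $d\subset C$, and each $z(X_d)$ is a nonzero multiple of $\xi_d^\vee$. The group $H^0$ also vanishes on $C\setminus d$.
\item[(G2)] If $Y'\subset R\bs Y$ is disjoint from $C$, then every field in $V_{Y'}$ is trivial on $C$.
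\end{itemize}
Let $F\subset\overline K$ be the algebraic closure of the field generated by the traces of $\rho$ on $Z\bs N$ and their iterated derivatives along $\fl_Y$. Let $r(Y)$ be the dimension of the space of derivations $F\to\overline K$ spanned by the restrictions of $V_{R\bs Y}$.

\begin{proposition}\label{prop:absorb}
We have $r(Y)\ge6h$. If $r(Y)<6h+6$, then $\fl_Y$ contains thirty pairwise commuting nonabelian subalgebras that kill $F$.
\end{proposition}

The first assertion is immediate. Since $H_0(R;\fg)=0=H^0(N;\fg)$, duality gives maps
\begin{equation}\label{eq:6h}
H_1(R\bs Z;\fg)\twoheadrightarrow H_1(R\bs Z,R;\fg)\cong H^1(Z\bs N,N;\fg)\hookrightarrow H^1(Z\bs N;\fg),
\end{equation}
and the middle terms have dimension $6h$. Now apply (G1).

From now on assume that $r(Y)<6h+6$. Conjugate $\rho$ so that it is defined over $F$ on $Z\bs N$.

\subsection{Lanes}\label{ss:lanes}

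Let $s,e\subset\partial Z$ be the feet of $\sfp$. A \emph{lane} is a rectangle with handles $\ell\subset Z$, whose two ends lie in $s$ and $e$ and are the ends of a sub-band of $\sfp$. Write $\widehat\ell$ for its union with that sub-band. The \emph{margins} of a lane, or of an arc from $s$ to $e$, are two ample strips running along its two sides.

Every lane has \emph{depth} $0$. To define depth $j+1$, parametrize both ends of $\ell$ by $[0,11]$, compatibly across the sub-band. We require $\ell$ to contain three lanes of depth $j$, its \emph{children}, at positions $1$, $6$ and $10$. We also require five arcs from $s$ to $e$, with the following positions of their endpoints:
\[
w_0:5\to5,\qquad w_1:3\to8,\qquad w_2:8\to3,\qquad w_3:4\to9,\qquad w_4:7\to2.
\]
The children and the arcs have margins, and all eight are disjoint, margins included. Such a pattern is obtained by drawing everything straight and adding a tube at each crossing.

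Close up the arcs by straight strands in the sub-band, to form four curves in $\widehat\ell$:
\[
b\text{ from }w_0,\qquad b'\text{ from }w_3,\qquad c\text{ from }w_1,w_2,\qquad c'\text{ from }w_3,w_4.
\]
The strands of $c$ join $3$ to $3$ and $8$ to $8$. The strands of $c'$ join the positions $2$ and $9$ of $e$ to the positions $4$ and $7$ of $s$.

Fix $h$ so large that $Z$ contains thirty lanes of depth $12$ for $\sfp$, and thirty for $\sfq$, all with margins and all disjoint. We add handles so that every margin, and every complementary region of the whole picture, has genus at least $3$.

Then $b$ and $b'$ meet once. The curves $c$ and $c'$ meet twice and bound no bigon, so they cross. The curves $b$ and $c'$ are disjoint, and all four curves miss the two outer closed-up children. The strands of each curve cut the sub-band into \emph{channels}. Each channel contains the sub-band of a child.

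\subsection{Jumps}

Suppose that $X$ is trivial on a connected subsurface $C$ with $H^0(C;\fg)=0$. Then $X$ lifts uniquely to derivations $\nabla^C_X$ of the fibers of $\fg$ over $C$ that commute with parallel transport in $C$. This lift is linear in $X$ and compatible with brackets.

Suppose that $X$ is trivial on the regions $C,C'$ on the two sides of an arc or a lane. Identify fibers along a transversal. Then $\nabla_X^{C'}-\nabla_X^C=\ad u$, and we call $u$ the \emph{jump} of $X$. If $X'$ is trivial on the union of $C$, $C'$ and the arc or lane, then compatibility with brackets gives
\begin{equation}\label{eq:jump}
\text{the jump of $[X',X]$ is $\nabla_{X'}u$.}
\end{equation}

For a lane $\ell$, let $W_\ell$ be the $F$-span of the restrictions of $\fl_{\widehat\ell}$ to $F$. For these fields we compute $z$ on $Z\bs N$. By (G2), for $X\in W_\ell$ the class $z(X)$ is dual to a unique element of $H_1(\ell,s\cup e;\fg)$. Its boundary, with suitable signs, is the pair of jumps at the two ends:
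\[
\partial X=(u_s,u_e)\in\fg_s\oplus\fg_e.
\]
Put
\[
\Lambda_\ell=\partial W_\ell,\qquad O_\ell=\{X\in W_\ell:z(X)=0\}.
\]
By (G1), every relative class with boundary in $\Lambda_\ell$ comes from $W_\ell$. By \eqref{eq:6h} and our assumption on $r(Y)$, we have $\dim O_\ell\le5$. By \eqref{eq:jump},
\begin{equation}\label{eq:parallel}
\nabla_X\Lambda_\ell\subset\Lambda_\ell\quad\text{if $X$ commutes with $\fl_{\widehat\ell}$ and is trivial on $\ell$ with its margins.}
\end{equation}

Passing to a child can only shrink $\Lambda$ and $O$, and $\dim\Lambda+\dim O\le11$. So every lane of depth $12$ contains a \emph{stable} lane, that is, one having the same $\Lambda$ and $O$ as each of its three children.

\subsection{Stable lanes}

Fix a stable lane $\ell$, with spaces $\Lambda$ and $O$. Let $f$ be one of the four curves $b,b',c,c'$. Call a relative cycle \emph{$f$-admissible} if it lies in $\ell\setminus f$ and, for each channel of $f$, its total boundary at the two ends of that channel lies in $\Lambda$.

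\begin{lemma}\label{lem:admissible}
Let $u$ be the jump of $X_f$ across an arc of $f$. Let $X\in W_\ell$, and suppose that $z(X)$ is dual to an $f$-admissible cycle. Then $X$ kills $\tr(u^2)$. If the cycle also misses the margins of the arcs of $f$, then $\nabla_Xu=0$.
\end{lemma}

\begin{proof}
In each channel, subtract from $X$ a field of the child in that channel with the same boundary. What remains is dual to an absolute cycle in $\ell\setminus f$. By (G1), we can remove this cycle by subtracting multiples of fields $X_d$ with $d\subset\ell\setminus f$. The remainder lies in $O$, and hence in the space of an outer child.

Thus $X$ is a linear combination of fields that commute with $X_f$ and are trivial across the arcs of $f$. By \eqref{eq:jump}, $u$ is parallel along each of them. So each of them kills $\tr(u^2)$. In the second case we choose the curves $d$ off the margins. All the connections are then computed on the same margins, and we may add them.
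\end{proof}

\begin{lemma}\label{lem:graph}
Either $\Lambda$ is the graph of an isomorphism $\fg_s\to\fg_e$, or $\fl_{\widehat\ell}$ contains a nonabelian subalgebra that kills $F$.
\end{lemma}

\begin{proof}
Suppose that $\Lambda$ is not such a graph. Let $D=W_{\ell'}$, where $\ell'$ is either outer child, so that $O\subset D$. We will find a pair, $(b,b')$ or $(c,c')$, whose fields generate a Lie algebra $\fa$ such that the second derived algebra of $\fa$ restricts into $D$, for both choices of $\ell'$. By Lemma \ref{lem:three}, the third derived algebra of $\fa$ then kills $F$. It is nonabelian by Lemma \ref{lem:free}.

If $z(X_b)=0$, then $X_b\in D$ and the pair $(b,b')$ works. So assume that $z(X_b)\ne0$.

\emph{Step 1: the shape of $\Lambda$.} Let $X$ lie in the Lie algebra of the middle child. Apply \eqref{eq:parallel} to the two outer children. The connections on both sides of the middle child preserve $\Lambda$, so $\partial X$ normalizes $\Lambda$. These elements span $\Lambda$, so $\Lambda$ is a subalgebra.

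Consider the fields $X_d$ with $d\subset\ell$ off the left child and its margins. Their connections preserve $\Lambda$ by \eqref{eq:parallel}. They also fix frames of $\fg_s$ and $\fg_e$ built from the holonomy of the left child. In these frames, $\Lambda$ is defined over the field $F_0\subset F$ killed by all these $X_d$. By (G1) and duality, the $X_d$ move the parallel transport along $w_j$ in all three directions. So this transport is an isomorphism $\fg_s\to\fg_e$ that is generic over $F_0$.

The element $\partial X_b$ is nonzero, and it lies in $\Lambda$ and in the graph of the transport along $w_0$. Hence $\Lambda$ meets the graph of every isomorphism of Lie algebras $\fg_s\to\fg_e$ nontrivially.

If $\Lambda$ surjects onto one factor, then it is a product of subalgebras, since $\mathfrak{sl}_2$ is simple and $\Lambda$ is not a graph. Otherwise its two projections are proper subalgebras that meet in generic position. They are therefore Borel subalgebras $\fb_s,\fb_e$. Let $\chi_s$ be the root of $\fb_s$, and let $\chi_e$ be minus the root of $\fb_e$. Each generic graph meets $\fb_s\oplus\fb_e$ in a line, and these lines span
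\[
\Lambda_0=\{(u,u')\in\fb_s\oplus\fb_e:\chi_s(u)=\chi_e(u')\}.
\]
This has codimension one in $\fb_s\oplus\fb_e$. We conclude that $\Lambda$ is either a product or equal to $\Lambda_0$.

\emph{Step 2: products.} Suppose that $\Lambda$ is a product. The cycle of $X_{b'}$ has boundary $(u_s,0)$ in one channel of $b$ and $(0,u_e)$ in the other. So it is $b$-admissible. Likewise the cycle of $X_b$ is $b'$-admissible. By Lemma \ref{lem:admissible} and \eqref{eq:jump}, the field $[X_b,X_{b'}]$ has no jump across $w_0$ or $w_3$. It therefore lies in $O\subset D$, and the pair $(b,b')$ works.

\emph{Step 3: weights.} Suppose now that $\Lambda=\Lambda_0$. By genericity, there is a unique parallel section along $w_j$ that lies in $\fb_s$ at $s$, lies in $\fb_e$ at $e$, and has $\chi_s=\chi_e=1$. Write $[w_j]$ for the resulting relative cycle. A combination of such cycles is admissible if, in each channel, the total weight that starts there equals the total weight that ends there.

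Let $f$ be one of the four curves. By \eqref{eq:parallel}, the connection of $X_f$ preserves $\Lambda$ in every channel. So the jumps of $X_f$ normalize $\fb_s$ and $\fb_e$. Hence the cycle of $X_f$ is a combination of the $[w_j]$ over the arcs of $f$. We call its coefficients the \emph{weights} of $f$. By Lemma \ref{lem:admissible}, a field with an $f$-admissible cycle kills the weights of $f$.

We claim that for one of the pairs $(f,f')=(b,b')$ or $(c,c')$, all weights of $f'$ are equal to a single $\lambda\in F$, and $X_{f'}$ kills the weights of $f$. Let $\lambda_3,\lambda_4$ be the weights of $c'$.

Suppose that $\lambda_3\ne\lambda_4$. The field $X_{c'}$ commutes with $X_b$, so it kills the weight of $b$ by \eqref{eq:jump}. The cycle $[w_3]+[w_4]$ is $b$-admissible. The cycle of $X_{b'}$ is a multiple of $[w_3]$, and so it differs from a multiple of the cycle of $X_{c'}$ by a $b$-admissible cycle. Thus $(b,b')$ satisfies the claim.

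Suppose that $\lambda_3=\lambda_4$. In the three channels of $c$, the starting weight minus the ending weight of $[w_3]+[w_4]$ is $(-1,2,-1)$. For the left and right push-offs of $[w_1]$ it is $(1,-1,0)$ and $(0,1,-1)$. Adding the difference of the push-offs does not change the homology class, and it makes the cycle $c$-admissible. Thus $(c,c')$ satisfies the claim.

\emph{Step 4: solvability.} If $\lambda=0$, then $X_{f'}\in D$ and we are done. Otherwise put $X=X_f$ and $X'=X_{f'}/\lambda$. A push-off of $f'$ is $f'$-admissible, so $X'\lambda=0$.

The connections of $X$ and $X'$ preserve the Borel subalgebras in every channel. So the sections defining the $[w_j]$ are parallel for them. Since $X'$ kills the weights of $f$, \eqref{eq:jump} shows that $[X,X']$ has no jumps. Thus $[X,X']\in O\subset D$.

The generators of $D$ commute with $X$ and kill $\lambda$, so $D$ kills every $X^i\lambda$. By induction on $i$, so does $X'$. Put
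\[
M=D+\sum_i\Q\,(X^i\lambda)X'.
\]
Then $[X,M]\subset M$ and $[M,M]\subset D$. The algebra $\fa$ restricts into $\Q X+M$, so its second derived algebra restricts into $D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:absorb}]
Suppose that the thirty subalgebras do not exist. By Lemma \ref{lem:graph}, each of $\sfp$ and $\sfq$ has a stable lane whose space, $\Lambda_\sfp$ or $\Lambda_\sfq$, is the graph of an isomorphism. We will show that $r(Y)\ge6h+6$, contrary to our assumption.

Choose three-dimensional spaces $W_\sfp$ and $W_\sfq$ of fields of the two middle children on which $\partial$ is injective.

Remove from $R\bs Z$ one outer child for $\sfp$ and one for $\sfq$, with their margins. There are four ways to do this, and $H_0$ vanishes on all intersections of the four resulting subsurfaces. By Mayer--Vietoris, their first homology groups span $H_1(R\bs Z;\fg)$. By (G1) and \eqref{eq:6h}, there are curves $d_1,\dots,d_{6h}$, each in one of these subsurfaces, whose classes $z(X_{d_i})$ are independent on $Z\bs N$.

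Suppose that
\[
X=\sum f_iX_{d_i}+X_\sfp+X_\sfq,\qquad X_\sfp\in W_\sfp,\quad X_\sfq\in W_\sfq,
\]
kills $F$. Then $X$ is trivial on $Z\bs N$. Its connection $\nabla_X$ preserves $\Lambda_\sfp$ and $\Lambda_\sfq$, because they are defined over $F$.

The ends of the two middle children cut the attaching arc into five segments $I_0,\dots,I_4$, with $I_0$ next to $N$. Over each segment, every summand of $X$ has its own connection, defined on the complement of its curve or lane. Write the difference between $\nabla_X$ and the sum of these connections as $\ad m_j$. Then $m_j$ is parallel along $I_j$. We have $m_0=0$, because all the connections over $I_0$ extend over $N$. The differences $m_{j+1}-m_j$ are, up to sign, the components of $\partial X_\sfp$ and $\partial X_\sfq$.

By \eqref{eq:parallel}, applied to the outer children, the connection of each summand preserves $\Lambda_\sfp$ on each side of the middle child for $\sfp$. The same holds for $\sfq$. The graph of an isomorphism is its own normalizer. So $\Lambda_\sfp$ matches $m_0$ with $m_3$ and $m_1$ with $m_2$, while $\Lambda_\sfq$ matches $m_1$ with $m_4$ and $m_2$ with $m_3$.

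Hence all the $m_j$ vanish. It follows that $X_\sfp=X_\sfq=0$, and then that all the $f_i$ vanish. Thus $r(Y)\ge6h+6$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The character variety gives $\ma(g)\le6g-6$. Suppose that $\ma(g)<6g-6$ for infinitely many $g$. By Theorem \ref{thm:CX}, there is a sequence of analytic actions with $g\to\infty$ and $n<6g-6$.

\emph{A decomposition of $S$.} Let $h$ be as in Section \ref{ss:lanes}. Picture $S$ as a sphere with blocks inserted. Blocks $R$ and $N$ of genus $2$ lie at the south and north poles. Along the equator lie $\lfloor(g-4)/h\rfloor$ blocks $Z_i$ of genus $h$, and fewer than $h$ further handles. Join $R$, $Z_i$ and $N$ along a meridian to form $G_i=R\bs Z_i\bs N$.

Put this picture in random position, and apply Proposition \ref{prop:good} to each $G_i$. Draw the three families from the other $Z_j$. Choose $\mathcal C$ and the closed subset, by Lemma \ref{lem:span}, to cover all the subsurfaces used in Section \ref{sec:absorb}, for a handle attached on either side of the meridian. We obtain a position in which all but $o(g)$ of the $G_i$ carry a representation $\rho_i$ as in the proposition. Call the corresponding $Z_i$ \emph{good}. Break the other $Z_i$ into handles along the equator. There are now $o(g)$ \emph{leftover} handles.

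Order the equator linearly. Repeatedly match a leftover handle with a good block adjacent to it among the objects not yet matched. For large $g$, every leftover handle is matched. Join matched pairs by disjoint strips in the southern hemisphere. For each good $Z_i$, let $Y_i$ be $Z_i$ together with its matched handle, if it has one. Then
\[
\sum_i\operatorname{genus}(Y_i)=g-4.
\]
Renumber the $Y_i$ so that $i<j$ whenever the strip of $Y_i$ crosses the meridian of $Z_j$. For $i\ne j$ we have the following.
\begin{itemize}
\item $R\bs Y_i$ is disjoint from $Z_j\bs N$.
\item $Y_i$ is disjoint from $Y_j$.
\item If $i<j$, then $R\bs Y_i$ is disjoint from $Y_j$.
\end{itemize}
Each $R\bs Y_i$ meets at most two of the original blocks $Z_j$. It therefore misses one of any three of our families, and Proposition \ref{prop:good}(2) applies to all of its subsurfaces. In particular, (G1) and (G2) hold.

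\emph{The count.} Define the field $F_i$ and the rank $r(Y_i)$ as in Section \ref{sec:absorb}. If $Y_i=Z_i$, then \eqref{eq:6h} gives $r(Y_i)\ge6h$. By the disjointness above and Proposition \ref{prop:good}(2), the field $F_j$ is killed by $V_R$, by $V_{Y_i}$ for $i\ne j$, and by $V_{R\bs Y_i}$ for $i<j$.

Let $\mathcal W$ be the space of vector fields that are trivial on $N$ with respect to $\rho_1$. It contains every $V_{R\bs Y_i}$. Its codimension is $9$, by (G1), because $H_1(G_1;\fg)$ surjects onto the nine-dimensional space $H^1(N;\fg)$. Let $\mathcal W_i\subset\mathcal W$ consist of the fields that kill $F_j$ for all $j\ge i$. Then $V_{R\bs Y_i}\subset\mathcal W_{i+1}$, so $\dim\mathcal W_{i+1}/\mathcal W_i\ge r(Y_i)$.

Let $m$ be the number of $i$ with $r(Y_i)<6\operatorname{genus}(Y_i)$. By Proposition \ref{prop:absorb}, each of these ranks falls short by at most $6$. Hence
\[
n\ge9+6(g-4)-6m+\dim\mathcal W_1.
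\]

The space $\mathcal W_1$ contains $V_R$, which has dimension at least $\dim H_1(R;\fg)=9$ by (G1). By Proposition \ref{prop:absorb}, it also contains $30m$ pairwise commuting nonabelian Lie algebras. Corollary \ref{cor:half} gives
\[
\dim\mathcal W_1\ge\max(9,15m)\ge9+6m.
\]
Therefore $n\ge18+6(g-4)=6g-6$, a contradiction.
\end{proof}

\end{document}
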